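\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Sums of rational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the sharp lower bound for the sumset $A+\cL A$ from integer matrices to arbitrary rational maps. Let $f$ be a dominant rational self-map of a $d$-dimensional variety, with dynamical degrees $\lambda_0,\dots,\lambda_d$. We show that every finite-dimensional space $V$ of rational functions satisfies
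$$\dim(V\cdot f^*V)\geq \Big(\prod_{i=1}^d\Big(1+\frac{\lambda_i}{\lambda_{i-1}}\Big)-\epsilon\Big)\dim V-O_\epsilon(\rk V),$$
where $\rk V$ is the analogue of the size of the largest coordinate projection of a set. The leading constant is best possible for every $f$. It is the Krachun--Petrov constant when $f$ is monomial, and in general it can be transcendental. In dimension one, we obtain $\dim(V\cdot f^*V)\geq(\deg f+1-o(1))\dim V$ for all $V$, which extends Bukh's bound for $|A+q\cdot A|$ from the map $x^q$ to every rational function.
\end{abstract}

\section{Introduction}

For a finite set $A\subset\ZZ^d$ and a matrix $\cL\in\Mat_d(\ZZ)$, let
$$A+\cL A=\{a+\cL a' : a,a'\in A\}.$$
How small can this set be in terms of $|A|$? When $d=1$, Bukh~\cite{B08} showed that $|A+q\cdot A|\geq(|q|+1)|A|-o(|A|)$, and Balog and Shakan~\cite{BS14} reduced the error to a constant. Bukh also proposed a version for several matrices, modelled on the Brunn--Minkowski inequality. Conlon and Lim~\cite{CL22} corrected his conjecture and proved it for two matrices, and Yan~\cite{Y26} has recently proved it for any number of matrices with the optimal error term.

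For most $\cL$, the constant suggested by the Brunn--Minkowski inequality is too small. The right one was found by Krachun and Petrov, first for compact sets~\cite{KP23} and then for finite sets~\cite{KP24}.

\begin{thm}[Krachun--Petrov]\label{thm:KP}
If the characteristic polynomial of $\cL\in\Mat_d(\ZZ)$ is irreducible, with roots $\alpha_1,\dots,\alpha_d$, then, for every finite $A\subset\ZZ^d$,
$$|A+\cL A|\geq\prod_{i=1}^d(1+|\alpha_i|)\cdot|A|-o(|A|).$$
\end{thm}

Conlon and Lim~\cite{CL25} then extended this to all sums of algebraic dilates. The purpose of this paper is to show that the phenomenon does not depend on linearity.

Let $k$ be an algebraically closed field of any characteristic. For $k$-subspaces $V,W$ of a field containing $k$, write $VW$ or $V\cdot W$ for the span of all products $vw$, and $V^m$ for the $m$-fold product. Unless we say otherwise, subspaces are non-zero and finite-dimensional over $k$. Products of subspaces are the standard linear analogue of sumsets (see, for example,~\cite{BCZ18,HLX02,Le14}). They include sumsets as a special case: if $V\subset k(x_1,\dots,x_d)$ is spanned by the monomials $x^a$ with $a\in A$ and $\sigma$ is the substitution $x^a\mapsto x^{\cL a}$, then
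$$|A+\cL A|=\dim(V\cdot\sigma V).$$
The right-hand side still makes sense when $V$ is any space of rational functions and $\sigma$ is any rational substitution.

From now on, $X\subseteq\PP^M$ is an irreducible projective variety over $k$ of dimension $d\geq1$, $F=k(X)$ is its function field, $f$ is a dominant rational map from $X$ to itself and $\sigma=f^*:F\to F$. There is no longer a matrix whose eigenvalues we could take. Their role is played by the basic invariants of algebraic dynamics.

\begin{defn}
Let $L_j$ be the pullback of the hyperplane class under $f^j$, taken on a birational model of $X$ where the relevant iterates are morphisms, and put $\delta_i(N)=(L_N^i\cdot L_0^{d-i})$. The \emph{dynamical degrees} of $f$ are the numbers $\lambda_i=\lim_{N\to\infty}\delta_i(N)^{1/N}$ for $0\leq i\leq d$. We set
$$\mu_i=\lambda_i/\lambda_{i-1},\qquad H(f)=\prod_{i=1}^d(1+\mu_i).$$
\end{defn}

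These limits exist, are birational invariants and satisfy $\lambda_0=1$ and $\mu_1\geq\dots\geq\mu_d>0$ (see~\cite{Da20,DS05,Tr20}). For a monomial map, the $\mu_i$ are the absolute values of the eigenvalues of $\cL$~\cite{FW12,Lin12}, so $H(f)$ is the constant in Theorem~\ref{thm:KP}.

Some error term is needed, since $V$ might come from a variety of lower dimension. In the discrete Brunn--Minkowski inequality of~\cite[Lemma~2.1]{CL22}, the error is measured by coordinate projections, and we will use their linear analogue.

\begin{defn}
For $t\in F\setminus k$, let $\rk_t V$ be the dimension over $k(t)$ of the $k(t)$-span of $V$. We call $t_1,\dots,t_s\in F\setminus k$ \emph{coordinates} if the elements $\sigma^jt_i$ with $j\geq0$ generate $F$ over $k$.
\end{defn}

Thus, $x_1,\dots,x_d$ are coordinates for any self-map of $\PP^d$. If $V$ is spanned by the monomials with exponents in $A$, then $\rk_{x_i}V$ is the size of the projection of $A$ along the $i$th axis. Our main result is the following.

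\begin{thm}\label{thm:main}
Let $f$ be a dominant rational self-map of $X$ and let $t_1,\dots,t_s$ be coordinates. For every $\epsilon>0$, there is a constant $D$ such that, for every subspace $V$ of $F$,
$$\dim(V\cdot\sigma V)\geq(H(f)-\epsilon)\dim V-D\max_i\rk_{t_i}V.$$
For every $f$, the statement becomes false if $H(f)$ is replaced by a larger number.
\end{thm}

On a curve, $\rk_tV\leq[F:k(t)]$ is bounded and $H(f)=\deg f+1$. We therefore have a complete analogue of Bukh's bound.

\begin{cor}\label{cor:curve}
If $f$ is a self-map of a curve of degree $q\geq 1$, such as any rational function of degree $q$, then, for every subspace $V$ of $F$,
$$\dim(V\cdot\sigma V)\geq(q+1)\dim V-o(\dim V).$$
\end{cor}

In higher dimensions, a space of polynomials of degree at most $m$ has $\rk_{x_i}V\leq(m+1)^{d-1}$, which gives the next corollary. For monomial $f$ and $V$, it includes the case of dense subsets of a box, to which the proof of Theorem~\ref{thm:KP} in~\cite{KP24} is reduced.

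\begin{cor}\label{cor:poly}
Let $f$ be a dominant rational self-map of $\PP^d$. If $V$ consists of polynomials of degree at most $m$ and $\dim V/m^{d-1}\to\infty$, then $\dim(V\cdot\sigma V)\geq(H(f)-o(1))\dim V$.
\end{cor}

The range here cannot be enlarged in general. If $f$ squares each variable and $V$ consists of all polynomials of degree at most $m$ in $d-1$ of the variables, then the ratio tends to $3^{d-1}$, while $H(f)=3^d$.

For the H\'enon map $(x,y)\mapsto(y,x+y^2)$, we have $\lambda_1=2$ and $\lambda_2=1$, so the optimal constant is $9/2$. Bell, Diller and Jonsson~\cite{BDJ20} constructed self-maps of the complex plane with $\lambda_1$ transcendental. Since $\lambda_2$ is a positive integer, the optimal constant $1+\lambda_1+\lambda_2/\lambda_1+\lambda_2$ for these maps is transcendental. This cannot happen for matrices.

On the way to Theorem~\ref{thm:main}, we prove an inequality with no error term at all. It is comparable to the bound for $|A+B+\{0,1\}^d|$ used by Green and Tao~\cite{GT06}.

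\begin{thm}\label{thm:exact}
For every $f$, there is a subspace $W$ of $F$ such that, for every subspace $V$ of $F$,
$$\dim(V\cdot\sigma V\cdot W)\geq H(f)\dim V.$$
\end{thm}

The arguments of~\cite{CL25,KP23,KP24} symmetrise along eigenspaces and apply Freiman's theorem, and we have neither tool here. Our proof has three steps. In Section~\ref{sec:BM}, we prove a discrete Brunn--Minkowski inequality in terms of conditional entropies. In Section~\ref{sec:exact}, we apply it along an orbit segment $V,\sigma V,\dots,\sigma^NV$, using a single valuation. The entropies telescope, so only the two ends need to be understood, and there they are governed by the degrees of $f^N$. This treats dense spaces, and the Frobenius map then gives Theorem~\ref{thm:exact}. In Section~\ref{sec:main}, we remove $W$ by finding a scale at which $V$ absorbs it. Finally, Section~\ref{sec:sharp} shows that $H(f)$ is best possible.

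\section{An entropic Brunn--Minkowski inequality}\label{sec:BM}

The arguments of this section are discrete versions of Knothe's proof~\cite{Kn57} of the Brunn--Minkowski inequality. We write $\Ent$ for Shannon entropy, with natural logarithms, and begin in one dimension.

\begin{lem}\label{lem:one}
Let $p,q$ be finitely supported probability distributions on $\ZZ$ and let $\phi,\psi$ be real functions on their supports. If $w:\ZZ\to[0,\infty)$ is finitely supported and $w(x+y)\geq e^{\phi(x)+\psi(y)}$ whenever $p(x)q(y)>0$, then
$$\sum_zw(z)+\max_zw(z)\geq e^{\EE_p\phi+\EE_q\psi}\big(e^{\Ent(p)}+e^{\Ent(q)}\big).$$
\end{lem}

\begin{proof}
List the supports as $x_0,x_1,\dots$ and $y_0,y_1,\dots$ so that $\phi$ and $\psi$ are non-increasing, and let $w_0\geq w_1\geq\cdots$ be the values of $w$ in decreasing order. The set $\{x_0,\dots,x_i\}+\{y_0,\dots,y_j\}$ has at least $i+j+1$ elements, so $w_{i+j}\geq e^{\phi(x_i)+\psi(y_j)}$. Define $\omega(\tau)=w_{\max(0,\lfloor\tau\rfloor-1)}$ for $\tau\geq0$. Its integral is the left-hand side of the lemma.

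Let $\alpha,\beta:[0,1]\to[0,\infty)$ be the increasing piecewise linear maps which start at $0$ and cross each interval $[i,i+1]$ at constant speed, in time $p(x_i)$ and $q(y_i)$, respectively. If $\alpha(u)\in(i,i+1)$ and $\beta(u)\in(j,j+1)$, then $\omega(\alpha(u)+\beta(u))\geq w_{i+j}$. By a change of variables and Jensen's inequality,
$$\int_0^\infty\omega\geq\int_0^1\omega(\alpha+\beta)(\alpha'+\beta')\geq\exp\Big(\EE_p\phi+\EE_q\psi+\int_0^1\log(\alpha'+\beta')\Big).$$
Since $\int\log\alpha'=\Ent(p)$, $\int\log\beta'=\Ent(q)$ and $\log(e^u+e^v)$ is convex in $(u,v)$, the lemma follows.
\end{proof}

For a non-zero, finitely supported $a:\ZZ^d\to[0,\infty)$, put $|a|=\sum_xa(x)$, let $\xi$ be a random vector with law $a/|a|$ and set
$$h_0(a)=\EE\log a(\xi),\qquad h_i(a)=\Ent(\xi_i\mid\xi_1,\dots,\xi_{i-1})\quad(1\leq i\leq d).$$
By the chain rule, $h_0(a)+h_1(a)+\dots+h_d(a)=\log|a|$. The weights below play the same part as the local densities in~\cite{KP24}.

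\begin{lem}\label{lem:BM}
Let $a,b:\ZZ^d\to[0,\infty)$ be non-zero and finitely supported, and let $c:\ZZ^d\to[0,T]$ be supported in a box with $R$ points on each side. If $c(x+y)\geq a(x)$ whenever $b(y)>0$, then
$$|c|+((R+1)^d-R^d)T\geq|a|\prod_{i=1}^d\big(1+e^{h_i(b)-h_i(a)}\big).$$
\end{lem}

\begin{proof}
The right-hand side equals $e^{h_0(a)}\prod_{i=1}^d(e^{h_i(a)}+e^{h_i(b)})$. We use induction on $d$, the case $d=0$ being trivial. Write $a_x,b_y,c_z$ for the functions on $\ZZ^{d-1}$ obtained by fixing the first coordinate, and let $p,q$ be the first marginals of $a/|a|$ and $b/|b|$. Define
$$w(z)=|c_z|+((R+1)^{d-1}-R^{d-1})T$$
if $z$ is a first coordinate of the box, and $w(z)=0$ otherwise. Then $\max w\leq(R+1)^{d-1}T$, so $\sum w+\max w$ is at most the left-hand side of the lemma.

For $2\leq i\leq d$, let $\theta_i=e^{h_i(b)}/(e^{h_i(a)}+e^{h_i(b)})$. The weighted AM--GM inequality gives
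$$\log(e^u+e^v)\geq(1-\theta_i)(u-\log(1-\theta_i))+\theta_i(v-\log\theta_i),$$
with equality at $(u,v)=(h_i(a),h_i(b))$. If $p(x)q(y)>0$, the induction hypothesis for $a_x,b_y,c_{x+y}$ therefore gives $w(x+y)\geq e^{\phi(x)+\psi(y)}$, where
$$\phi(x)=h_0(a_x)+\sum_{i=2}^d(1-\theta_i)(h_{i-1}(a_x)-\log(1-\theta_i)),\qquad\psi(y)=\sum_{i=2}^d\theta_i(h_{i-1}(b_y)-\log\theta_i).$$
Now $\EE_ph_0(a_x)=h_0(a)$ and $\EE_ph_{i-1}(a_x)=h_i(a)$ for $i\geq2$, and similarly for $b$. Hence,
$$\EE_p\phi+\EE_q\psi=h_0(a)+\sum_{i=2}^d\log\big(e^{h_i(a)}+e^{h_i(b)}\big).$$
As $\Ent(p)=h_1(a)$ and $\Ent(q)=h_1(b)$, Lemma~\ref{lem:one} completes the induction.
\end{proof}

\section{Bounding $V\cdot\sigma V\cdot W$}\label{sec:exact}

Let $z_0,\dots,z_M$ be homogeneous coordinates, with $z_0$ not identically zero on $X$, and let $U\subset F$ be the span of the ratios $z_j/z_0$. Since $U$ generates $F$, every subspace $V$ has a non-zero multiple $gV$ contained in some $U^m$. Replacing $V$ by $gV$ does not change $\dim(V\cdot\sigma V)$.

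The numbers $\delta_i(N)$ are positive integers, and $\delta_0=\delta_0(N)$ is the degree of $X$. By~\cite[Corollary~1.3]{JL23}, $\delta_i(N+N')\leq2^d\delta_i(N)\delta_i(N')$. Fekete's lemma then gives
\begin{equation}\label{eq:fekete}
\delta_i(N)\geq2^{-d}\lambda_i^N=2^{-d}(\mu_1\cdots\mu_i)^N.
\end{equation}

We first turn subspaces into functions on $\ZZ^d$, using a flag valuation as in the theory of Okounkov bodies~\cite{KK12,LM09}. Related bounds for such valuations appear in~\cite{JL23}.

\begin{lem}\label{lem:val}
Fix $N\geq1$ and write $\delta_i=\delta_i(N)$. One can assign to each subspace $V$ of $F$ a function $a_V:\ZZ^d\to\{0,1,\dots,\delta_d\}$ with $|a_V|=\dim V$ so that:
\begin{enumerate}
\item $a_{gV}=a_V$ for all non-zero $g\in F$, and $a_{VV'}(x+y)\geq a_V(x)$ whenever $a_{V'}(y)>0$;
\item if $V\subseteq U^m$, then $a_V$ is supported in $\prod_{i=1}^d[0,m\delta_{i-1}/\delta_i]$;
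\item if $V\subseteq U^m$, then $a_{\sigma^NV}$ is supported in $[0,m]^d$ and is at most $\delta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma\subseteq X\times X$ be the closure of the graph of $f^N$, with projections $\pi_1,\pi_2$. Its function field is $F$, and $L_0,L_N$ are the pullbacks of the hyperplane class under $\pi_1,\pi_2$. Let $k'=k(c_{ij})$, where the $c_{ij}$ with $1\leq i\leq d$ and $0\leq j\leq M$ are indeterminates. Let $\ell_i=\sum_jc_{ij}\pi_2^*z_j$, a section of $L_N$ on $Y_0=\Gamma_{k'}$, and let $Y_i$ be the subscheme $\ell_1=\dots=\ell_i=0$.

The same equations cut out a vector bundle over $\Gamma$ inside $\Gamma\times\mathbb{A}^{d(M+1)}$. This bundle maps onto the affine space, because $\pi_2$ is onto $X$, and $Y_i$ is its generic fibre. It follows that $Y_i$ is integral of dimension $d-i$. In particular, $Y_d$ is a point whose residue field has degree $(L_N^d)=\delta_d$ over $k'$. This point lies over the generic point of $\Gamma$, so every non-zero element of $F$ is a unit there.

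The local ring of $Y_{i-1}$ along $Y_i$ is a discrete valuation ring with uniformiser $\tau_i=\ell_i/\pi_2^*z_0$. For a non-zero rational function $u=u_0$ on $Y_0$, let $v_i$ be the order of $u_{i-1}$ along $Y_i$ and let $u_i$ be the restriction of $u_{i-1}\tau_i^{-v_i}$ to $Y_i$. Then $v(u)=(v_1,\dots,v_d)$ is a valuation with values in the lexicographically ordered group $\ZZ^d$, and it vanishes on $F\setminus\{0\}$. Put
$$a_V(x)=\dim_{k'}\big(\{u\in k'V:v(u)\geq x\}/\{u\in k'V:v(u)>x\}\big).$$
These numbers sum to $\dim_{k'}k'V=\dim V$. The leading coefficient $u\mapsto u_d$ embeds each quotient in $k'(Y_d)$, so $a_V\leq\delta_d$. Multiplication by an element of valuation $y$ embeds the quotient for $V$ at $x$ in the quotient for $VV'$ at $x+y$. This proves (1).

For (2), view a non-zero $u\in k'U^m$ as a section of $mL_0$. The ideal of $Y_i$ in $Y_{i-1}$ is prime and locally generated by $\ell_i$. Inductively, $v_i\geq0$ and dividing by $\ell_i^{v_i}$ leaves a non-zero regular section of $mL_0-(v_1+\dots+v_i)L_N$ on $Y_{i-1}$. Intersecting its divisor with $L_0^{d-i}$, where $L_0$ is nef, gives
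$$m\delta_{i-1}-(v_1+\dots+v_i)\delta_i\geq0.$$

For (3), view $u\in k'\sigma^NU^m$ as a section of $mL_N$. The same argument, intersecting with $L_N^{d-i}$, gives $0\leq v_i\leq m$. Moreover, $Y_i$ is the preimage under $\pi_2$ of a generic linear section $X_i$ of $X_{k'}$, which it dominates, and $\tau_i$ is the pullback of a uniformiser along $X_i$. The leading coefficient of $u$ therefore lies in $k'(X_d)$, which has degree $\delta_0$ over $k'$.
\end{proof}

We can now handle dense subspaces. We allow general numbers $\nu_i$ in place of the $\mu_i$, since we will later reduce $f$ modulo a prime.

\begin{lem}\label{lem:dense}
Fix $N\geq1$, $0<\beta\leq1$ and $\nu_1\geq\dots\geq\nu_d>0$ such that $\delta_i(N)\geq2^{-d}(\nu_1\cdots\nu_i)^N$ for $1\leq i\leq d$. As $m\to\infty$, every $V\subseteq U^m$ with $\dim V\geq\beta m^d$ satisfies
$$\dim(V\cdot\sigma V)\geq\Big(\frac{\beta}{4^d\delta_0^2}\Big)^{1/N}\prod_{i=1}^d(1+\nu_i)\cdot\dim V-O(m^{d-1}).$$
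\end{lem}

\begin{proof}
Write $n=\dim V$, $\eta=\beta/(4^d\delta_0^2)$, $\delta_i=\delta_i(N)$ and $a_j=a_{\sigma^jV}$. For $0\leq j<N$, the space $\sigma^jV\cdot\sigma^{j+1}V$ has the same dimension as $V\cdot\sigma V$ and lies in $(\sigma^jU\cdot\sigma^{j+1}U)^m$. It therefore has a multiple inside $U^{Cm}$, with $C$ independent of $m$ and $V$. By Lemma~\ref{lem:val}, we may apply Lemma~\ref{lem:BM} with $R=O(m)$ and $T=\delta_d$ to get
$$\frac{\dim(V\cdot\sigma V)+O(m^{d-1})}{n}\geq\prod_{i=1}^d\big(1+e^{h_i(a_{j+1})-h_i(a_j)}\big).$$
Take logarithms and average over $j$. Since $\log(1+e^x)$ is convex,
\begin{equation}\label{eq:chain}
\log\frac{\dim(V\cdot\sigma V)+O(m^{d-1})}{n}\geq\sum_{i=1}^d\log(1+e^{x_i}),\qquad\text{where }x_i=\frac{h_i(a_N)-h_i(a_0)}{N}.
\end{equation}

Assume that $m\geq\max_i\delta_i$. Part (2) of Lemma~\ref{lem:val} gives $h_i(a_0)\leq\log(2m\delta_{i-1}/\delta_i)$ for $i\geq1$. Part (3) gives $h_0(a_N)\leq\log\delta_0$ and $h_i(a_N)\leq\log2m$ for $i\geq1$. Hence, for $1\leq r\leq d$,
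$$\sum_{i=1}^rh_i(a_0)\leq r\log2m+\log\frac{\delta_0}{\delta_r},\qquad\sum_{i=1}^rh_i(a_N)\geq\log\frac n{\delta_0}-(d-r)\log2m,$$
where the second bound uses the chain rule. Subtracting and using the hypotheses on $n$ and $\delta_r$, we obtain
$$S_r:=\sum_{i=1}^r(x_i-\log\nu_i)\geq\frac{\log\eta}{N}.$$
Let $\theta_i=\nu_i/(1+\nu_i)$ and $\theta_{d+1}=0$, so that the $\theta_i$ are non-increasing and less than $1$. By convexity and summation by parts,
$$\sum_{i=1}^d\log\frac{1+e^{x_i}}{1+\nu_i}\geq\sum_{i=1}^d\theta_i(x_i-\log\nu_i)=\sum_{r=1}^d(\theta_r-\theta_{r+1})S_r\geq\frac{\log\eta}{N}.$$
Together with~\eqref{eq:chain}, this proves the lemma.
\end{proof}

A finite set can be thickened to a dense one by dilating it by $q$ and adding a cube of side $q$. For subspaces, dilation is available in positive characteristic through Frobenius powers, as in Hilbert--Kunz theory~\cite{Mo83}.

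\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We first define $W$. Choose a separating transcendence basis $x=(x_1,\dots,x_d)$ of $F$ and a primitive element $y$ for $F/k(x)$ which is integral over $k[x]$. Let $G$ be the minimal polynomial of $y$, of degree $e$, and let $y_0^*,\dots,y_{e-1}^*$ be the basis dual to $1,y,\dots,y^{e-1}$ under the trace to $k(x)$. Put
$$Q=\ang{1,x_1}\cdots\ang{1,x_d},\qquad S=Q\cdot\sigma Q.$$
Choose a non-zero $g\in k[x]$ and an integer $c\geq 1$ such that $G$ has total degree at most $c$, while the $gy_j^*$ and the elements of $gS$ are polynomials in $x,y$ of total degree at most $c$. Let $W$ be the span of the monomials $x^\alpha y^j$ with $0\leq\alpha_i\leq2c^2$ and $0\leq j<e$.

Given $V$, choose a non-zero $g_1$ and an integer $C\geq 1$ with $g_1VQ\subseteq U^C$. We will show that, for every $N$,
\begin{equation}\label{eq:N}
\dim(V\cdot\sigma V\cdot W)\geq\big((4C)^d\delta_0^2\big)^{-1/N}H(f)\dim V.
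\end{equation}
The theorem follows on letting $N\to\infty$.

Suppose first that $k$ has characteristic $p>0$ and let $q$ be a power of $p$. For a subspace $E$, write $E^{[q]}=\{u^q:u\in E\}$, a subspace of the same dimension. The monomials $x^\alpha$ with $0\leq\alpha_i<q$ span $Q^{q-1}$ and form a basis of $F$ over its subfield of $q$th powers. Therefore,
\begin{equation}\label{eq:frob}
\dim(E^{[q]}Q^{q-1})=q^d\dim E.
\end{equation}

We claim that $g^{2q}S^q\subseteq W^{[q]}Q^{q-1}$. Since $\Tr(u^q)=\Tr(u)^q$, the elements $(y_j^*)^q$ are dual to the $y^{jq}$. Hence, for $z\in S^q$,
$$g^{2q}z=\sum_{j=0}^{e-1}\Tr\big(g^qz\,(gy_j^*)^q\big)\,y^{jq}.$$
By Newton's identities, the trace of a polynomial in $x,y$ of degree at most $r$ is a polynomial in $x$ of degree at most $cr$. Each coefficient above thus has degree at most $2c^2q$. Dividing the exponents of its monomials by $q$ proves the claim.

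Now let $Z=g_1^qV^{[q]}Q^{q-1}$. This is a subspace of $U^{Cq}$ of dimension $q^d\dim V$. By the claim, a multiple of $Z\cdot\sigma Z$ lies in $(V\cdot\sigma V\cdot W)^{[q]}Q^{q-1}$, so~\eqref{eq:frob} gives
$$\dim(Z\cdot\sigma Z)\leq q^d\dim(V\cdot\sigma V\cdot W).$$
By~\eqref{eq:fekete}, Lemma~\ref{lem:dense} applies to $Z$ with $m=Cq$, $\beta=C^{-d}$ and $\nu_i=\mu_i$. Dividing by $q^d$ and letting $q\to\infty$ gives~\eqref{eq:N}.

Suppose now that $k$ has characteristic zero, and fix $V$ and $N$. The variety $X$, the map $f$, the elements chosen above, a basis of $V$ and the finitely many identities that express the required inclusions are all defined over a finitely generated subring of $k$. After inverting one element of this ring, we may assume that the following hold modulo each maximal ideal.
\begin{itemize}
\item $X$ is geometrically integral of the same dimension and degree, and $f$ is dominant.
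\item The numbers $\delta_i(N)$ are unchanged. This follows from generic flatness for the graph of $f^N$ and the constancy of intersection numbers in flat families.
\item The chosen elements are defined and retain the properties used to choose them.
\item The basis of $V$ remains independent, and the linear relations among the products that span $V\cdot\sigma V\cdot W$ persist.
\end{itemize}
The residue field is finite. We run the previous argument over its algebraic closure, taking for $\nu_i$ the numbers $\mu_i$ of the original map. This gives~\eqref{eq:N} for the reduction. Since $\dim V$ is unchanged and $\dim(V\cdot\sigma V\cdot W)$ has not increased, \eqref{eq:N} also holds over $k$.
\end{proof}

\section{Bounding $V\cdot\sigma V$}\label{sec:main}

In this section, we deduce the inequality in Theorem~\ref{thm:main}. We start with Petridis's lemma~\cite{Pe12}, which was adapted to subspaces by Lecouvey~\cite{Le14}.

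\begin{lem}\label{lem:petridis}
Let $V,E$ be subspaces and suppose that $B\subseteq V$ minimises $K=\dim(BE)/\dim B$. Then $\dim(BES)\leq K\dim(BS)$ for every subspace $S$.
\end{lem}

\begin{proof}
Let $u_1,u_2,\dots$ be a basis of $S$, let $S_i$ be the span of the first $i$ of these and let $B_i=\{b\in B:bu_i\in BS_{i-1}\}$, which may be zero. Then $\dim BS_i-\dim BS_{i-1}=\dim B-\dim B_i$. Since $B_iEu_i\subseteq BES_{i-1}$,
$$\dim BES_i-\dim BES_{i-1}\leq\dim BE-\dim B_iE\leq K(\dim B-\dim B_i).$$
Summing over $i$ gives the result.
\end{proof}

As for sets, the lemma immediately yields the triangle and Pl\"unnecke inequalities
\begin{equation}\label{eq:ruzsa}
\dim(ES)\leq\frac{\dim(VE)}{\dim V}\dim(VS),\qquad\dim(E^l)\leq\Big(\frac{\dim(VE)}{\dim V}\Big)^l\dim V.
\end{equation}
We will need growth that is polynomial in $l$. For sets, this comes from Ruzsa's covering lemma. For subspaces, we use a dimension count.

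\begin{lem}\label{lem:cover}
Suppose that $\dim V=\dim V'=n$ and $\dim(VV')\leq Kn$, and let $m=\lfloor4K\rfloor+1$. Then there are $B\subseteq V$ and $Y\subseteq V'$, each of dimension at least $n/2$, such that
$$\dim(YB^bS)\leq(b+1)^m\dim(YS)$$
for all $b\geq0$ and all subspaces $S$.
\end{lem}

\begin{proof}
Choose $B\subseteq V$ and $Y\subseteq V'$, allowing zero, to minimise $\dim(YB)-2K(\dim Y+\dim B)$. Comparison with $(V,V')$ gives $\dim Y+\dim B\geq3n/2$, so both dimensions are at least $n/2$. Moreover, if $Y'\subseteq Y$ and $B'\subseteq B$ each have codimension $\rho$, then $Y'B'$ has codimension at most $4K\rho$ in $YB$.

A non-zero linear functional $\phi$ on $YB$ defines a non-zero bilinear form $(y,b)\mapsto\phi(yb)$. Let $\Sigma_\rho$ be the locally closed set of $\phi$ for which this form has rank $\rho$, and let $Y_\phi\subseteq Y$ and $B_\phi\subseteq B$ be its two kernels. A tangent vector to the variety of bilinear forms of rank $\rho$ vanishes on the product of the two kernels. Every tangent vector to $\Sigma_\rho$ at $\phi$ therefore annihilates $Y_\phi B_\phi$, so $\dim\Sigma_\rho\leq4K\rho$.

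It follows that the tuples $(b_1,\dots,b_m)$ of elements of $B$ which lie in a common $B_\phi$ form a set of dimension at most
$$\max_{\rho\geq1}\big(4K\rho+m(\dim B-\rho)\big)<m\dim B.$$
Choose a tuple outside this set and let $B_0$ be its span. No non-zero functional annihilates $YB_0$, so $YB=YB_0$. Hence, $YB^b=YB_0^b$ for all $b$, and the lemma follows from $\dim B_0^b\leq(b+1)^m$.
\end{proof}

Next, we describe how a subspace looks at different scales in the direction of a fixed $t\in F\setminus k$. Let $P_r$ be the space of polynomials in $t$ of degree less than $r$, with $P_r=0$ for $r\leq0$. For a subspace $E$ and $r\geq1$, put
$$g_E(r)=\dim(EP_r),\qquad\gamma_E(r)=\frac{\dim\{z\in F:zP_{r+1}\subseteq EP_r\}}{g_E(r)}.$$

\begin{lem}\label{lem:blocks}
For every subspace $E$, the following hold:
\begin{enumerate}
\item $g_E(r')\geq\min(1,r'/r)\,g_E(r)$ for all $r,r'\geq1$;
\item $\gamma_E(r)<1$, and $EP_r$ contains $zP_\ell$ for some $z\neq0$ and some $\ell\geq r/(1-\gamma_E(r))$;
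\item $\displaystyle0\leq\log\frac{\dim E}{\rk_tE}-\sum_{r\geq1}\frac{\gamma_E(r)}{r+1}\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $t$ maps $EP_{r+1}/EP_r$ onto $EP_{r+2}/EP_{r+1}$ for all $r\geq0$. Thus, $g_E$ is increasing and concave with $g_E(0)=0$, which gives (1).

Let $Z=EP_r$. Every non-zero combination of the maps $1,t:Z\to Z+tZ$ is injective. By Kronecker's classification of matrix pencils~\cite[Chapter~XII]{Ga59}, there are therefore non-zero $z_1,\dots,z_\rho$ and positive integers $\ell_1,\dots,\ell_\rho$ with
$$Z=\bigoplus_iz_iP_{\ell_i},\qquad Z+tZ=\bigoplus_iz_iP_{\ell_i+1}.$$
In particular, $\rho=g_E(r+1)-g_E(r)$ and, by induction on $j$,
$$\{z:zP_{j+1}\subseteq Z\}=\bigoplus_iz_iP_{\ell_i-j}.$$
For $j=r-1$, this space contains $E$. Since $Z=EP_r$, every $\ell_i$ must be at least $r$. Taking $j=r$, we find that $\gamma_E(r)=1-r\rho/g_E(r)$. The average of the $\ell_i$ is then $r/(1-\gamma_E(r))$, which gives (2).

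The same formula shows that
$$\frac{g_E(r+1)}{r+1}=\frac{g_E(r)}r\Big(1-\frac{\gamma_E(r)}{r+1}\Big).$$
Here $g_E(1)=\dim E$. Writing $E$ in a $k(t)$-basis and clearing denominators shows that $g_E(r)/r\to\rk_tE$. Part (3) now follows from $u\leq-\log(1-u)\leq u+u^2$ for $0\leq u\leq1/2$.
\end{proof}

The next lemma is our substitute for Freiman's theorem. Its proof compares a space with its powers across all scales, an idea familiar from Hochman's inverse theorem for entropy~\cite{Ho14}.

\begin{lem}\label{lem:long}
For every $K\geq1$ and every integer $M\geq2$, there is a constant $D$ with the following property. If $\dim V=\dim V'=n$, $\dim(VV')\leq Kn$ and $n\geq D\rk_tV$, then there are $r\geq1$ and $z\neq0$ such that
$$z\ang{1,t}^{Mr}\subseteq V\ang{1,t}^r.$$
\end{lem}

\begin{proof}
Take $B,Y,m$ from Lemma~\ref{lem:cover} and write $Y_b=YB^b$. If $\gamma_B(r)>1-1/M$ for some $r$, we are done by Lemma~\ref{lem:blocks}(2). Suppose then that $\gamma_B(r)\leq1-1/M$ for all $r$. We will bound $\Lambda=\log(\dim B/\rk_tB)$ in terms of $K$ and $M$. Since $\Lambda\geq\log(D/2)$, this is a contradiction when $D$ is large.

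Fix $r$ with $\gamma_B(r)>0$. By Lemma~\ref{lem:blocks}(2), there are $z\neq0$ and $\ell\geq r\gamma_B(r)$ with $zP_{r+\ell}\subseteq BP_r$. Using this inclusion twice,
$$z^2P_{r+2\ell}=zP_{\ell+1}\cdot zP_{r+\ell}\subseteq zP_{\ell+1}\cdot BP_r=B\cdot zP_{r+\ell}\subseteq B^2P_r.$$
Hence, $(z^2Y_bP_{2\ell})P_{r+1}\subseteq Y_{b+2}P_r$ for every $b$. By the definition of $\gamma$ and Lemma~\ref{lem:blocks}(1),
$$\gamma_{Y_{b+2}}(r)\geq\frac{g_{Y_b}(2\ell)}{g_{Y_{b+2}}(r)}\geq\min(1,2\gamma_B(r))\frac{g_{Y_b}(r)}{g_{Y_{b+2}}(r)}\geq\frac M{M-1}\,\gamma_B(r)\,\frac{g_{Y_b}(r)}{g_{Y_{b+2}}(r)}.$$
The inequality between the outer terms also holds when $\gamma_B(r)=0$.

Choose $N$, depending only on $K$ and $M$, such that $\kappa=\frac M{M-1}(2N+1)^{-m/N}>1$, and average over $b=0,2,\dots,2N-2$. The product of the $N$ ratios on the right is $g_Y(r)/g_{Y_{2N}}(r)\geq(2N+1)^{-m}$, so the AM--GM inequality gives
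$$\frac1N\sum_{j=1}^N\gamma_{Y_{2j}}(r)\geq\kappa\,\gamma_B(r).$$
For $1\leq j\leq N$, we have $\dim Y_{2j}\leq2(2N+1)^m\dim B$ and $\rk_tY_{2j}\geq\rk_tB$. Dividing by $r+1$, summing over $r$ and applying Lemma~\ref{lem:blocks}(3) on both sides, we conclude that
$$\Lambda+\log2+m\log(2N+1)\geq\kappa(\Lambda-1).$$
This bounds $\Lambda$, as required.
\end{proof}

The scale $r$ may be different for different coordinates, and a box with very unequal sides need not resemble its image under $\sigma$. We deal with this by using the images of the coordinates as well. Fix $J\geq d$ such that the $\sigma^jt_i$ with $j<J$ generate $F$, and put
$$T_i=\ang{1,t_i}\ang{1,\sigma t_i}\cdots\ang{1,\sigma^{J-1}t_i}.$$
Let $W$ be as in Theorem~\ref{thm:exact}.

\begin{lem}\label{lem:box}
There is an integer $R\geq2$ such that, for all positive integers $r_1,\dots,r_s$, the space $T=T_1^{r_1}\cdots T_s^{r_s}$ satisfies $g\,T\cdot\sigma T\cdot W\subseteq T^R$ for some $g\neq0$.
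\end{lem}

\begin{proof}
Let $u_i=\sigma^Jt_i$, so that $\sigma T_i\subseteq T_i\ang{1,u_i}$. The $d+1$ elements $t_i,\dots,\sigma^dt_i$ are algebraically dependent, so one of them is algebraic over the field generated by its predecessors. Applying a power of $\sigma$, we see that $u_i$ is algebraic over $k(t_i,\dots,\sigma^{J-1}t_i)$. It therefore satisfies an equation of some degree $e_i\geq 1$ with coefficients in $T_i^c$, for some $c$, and with leading coefficient $\alpha_i\neq0$. This gives $\alpha_i\ang{1,u_i}^{e_i}\subseteq T_i^c\ang{1,u_i}^{e_i-1}$ and so, by induction,
$$\alpha_i^r\ang{1,u_i}^r\subseteq T_i^{cr}\ang{1,u_i}^{e_i-1}$$
for all $r$. Since $T_1\cdots T_s$ generates $F$, we may increase $c$ so that the fixed space $W\prod_i\ang{1,u_i}^{e_i-1}$ has a multiple inside $(T_1\cdots T_s)^c\subseteq T^c$. We may then take $R=2c+2$.
\end{proof}

We now have all the ingredients for the lower bound.

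\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main}]
Write $H=H(f)$, $n=\dim V$ and $\dim(V\cdot\sigma V)=Kn$. We may assume that $K\leq H$. Set $K_1=H(JH^{J+1})^{sJ+2}$ and choose $l\geq 1$ with $HK_1^{-1/l}\geq H-\epsilon$. Let $M=R^l$ and let $D_0$ be the constant of Lemma~\ref{lem:long} for $H$ and $M$. With $D=HD_0$, the inequality is trivial unless $n\geq D_0\rk_{t_i}V$ for every $i$, so we assume this.

Lemma~\ref{lem:long}, with $V'=\sigma V$, gives $r_i\geq1$ and $z_i\neq0$ such that $z_i\ang{1,t_i}^{Mr_i}\subseteq V\ang{1,t_i}^{r_i}$. Apply $\sigma^j$ for each $j<J$ and multiply all of the resulting inclusions together. Writing $T=\prod_iT_i^{r_i}$ and $E=V+\sigma V+\dots+\sigma^{J-1}V$, we obtain
\begin{equation}\label{eq:absorb}
zT^M\subseteq E^{sJ}T
\end{equation}
for some $z\neq0$. The first inequality in~\eqref{eq:ruzsa} gives $\dim V^2\leq H^2n$ and, inductively, $\dim(V\cdot\sigma^jV)\leq H^jn$ for $j\geq1$. Hence, $\dim(VE)\leq JH^{J+1}n$, and the second inequality in~\eqref{eq:ruzsa} gives $\dim E^{sJ+2}\leq K_1n/H$.

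Let $B\subseteq V$ minimise $\dim(B\cdot\sigma V)/\dim B$. The minimum is at most $K$ and $\dim(B\cdot\sigma V)\geq n$, so $\dim B\geq n/H$. By~\eqref{eq:absorb} and~\eqref{eq:ruzsa},
$$\dim(BT^M)\leq\dim(BE^{sJ}\cdot T)\leq\frac{\dim(B^2E^{sJ})}{\dim B}\dim(BT)\leq K_1\dim(BT).$$
There is therefore some $a\in\{1,R,\dots,R^{l-1}\}$ with $\dim(BT^{Ra})\leq K_1^{1/l}\dim(BT^a)$.

We apply Theorem~\ref{thm:exact} to $BT^a$, then Lemma~\ref{lem:box} to $T^a$, and then Lemma~\ref{lem:petridis}. This gives
\begin{align*}
H\dim(BT^a)&\leq\dim(B\cdot\sigma B\cdot T^a\cdot\sigma T^a\cdot W)\leq\dim(B\cdot\sigma V\cdot T^{Ra})\\
&\leq K\dim(BT^{Ra})\leq KK_1^{1/l}\dim(BT^a).
\end{align*}
Thus, $K\geq HK_1^{-1/l}\geq H-\epsilon$.
\end{proof}

\section{Spaces for which $V\cdot\sigma V$ is small}\label{sec:sharp}

It remains to show that $H(f)$ is best possible. For matrices, this is done with a convex body adapted to the eigenspaces. Here we use a space adapted to a long orbit segment, together with the reverse Khovanskii--Teissier inequality in the form proved by Jiang and Li~\cite[Theorem~3.5]{JL23}.

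\begin{thm}[Jiang--Li]\label{thm:JL}
If $A,B_1,\dots,B_r,C_1,\dots,C_{d-r}$ are nef divisors on a projective variety of dimension $d$, where $1\leq r<d$, then
$$(A^d)\,(B_1\cdots B_r\cdot C_1\cdots C_{d-r})\leq\binom dr(B_1\cdots B_r\cdot A^{d-r})\,(A^r\cdot C_1\cdots C_{d-r}).$$
\end{thm}

This gives the following bound for mixed degrees, of the kind used by Xie~\cite{X24}.

\begin{lem}\label{lem:mixed}
For every $\eta>0$, there is a constant $C$ such that, whenever $j_1\geq\dots\geq j_d\geq0$,
$$(L_{j_1}\cdots L_{j_d})\leq C(1+\eta)^{j_1}\mu_1^{j_1}\cdots\mu_d^{j_d}.$$
\end{lem}

\begin{proof}
Let $I_r=(L_{j_r}^r\cdot L_{j_{r+1}}\cdots L_{j_d})$, so that $I_1$ is the left-hand side and $I_d=\delta_d(j_d)$. For $r<d$, apply Theorem~\ref{thm:JL} to $I_r$ with $A=L_{j_{r+1}}$ and $B_1=\dots=B_r=L_{j_r}$. By the projection formula, $(L_{j_r}^r\cdot A^{d-r})/(A^d)=\delta_r(j_r-j_{r+1})/\delta_0$, so
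$$I_r\leq2^d\delta_r(j_r-j_{r+1})I_{r+1}.$$
With $j_{d+1}=0$, we get $I_1\leq2^{d^2}\prod_{r=1}^d\delta_r(j_r-j_{r+1})$. The lemma follows, since $\delta_r(j)=O((1+\eta)^j\lambda_r^j)$ and $\prod_r\lambda_r^{j_r-j_{r+1}}=\prod_r\mu_r^{j_r}$.
\end{proof}

The next result shows that the constant cannot be increased in either Theorem~\ref{thm:main} or Theorem~\ref{thm:exact}.

\begin{thm}
For every $\epsilon>0$, there is a subspace $Z$ such that the spaces $V_m=Z^m$ have the following properties. For each fixed $t\in F\setminus k$, $\rk_tV_m=o(\dim V_m)$. For each fixed subspace $W$ and all large $m$,
$$\dim(V_m\cdot\sigma V_m\cdot W)\leq(H(f)+\epsilon)\dim V_m.$$
\end{thm}

\begin{proof}
Define
$$Z_N=\prod_{j=0}^N(\sigma^jU)^{\binom Nj},\qquad\Delta_N=\sum_{j=0}^N\binom NjL_j,$$
noting that $Z_N\cdot\sigma Z_N=Z_{N+1}$. On the graph of $(f,\dots,f^N)$, the space $Z_N$ is a base-point-free linear system in $\Delta_N$. As it contains $U$, the associated morphism is birational onto its image. Hence,
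$$\dim Z_N^m=(\Delta_N^d)\frac{m^d}{d!}+O(m^{d-1}).$$
Expanding $(\Delta_N^d)$, sorting the indices and using Lemma~\ref{lem:mixed}, we get
$$1\leq(\Delta_N^d)\leq d!\,C(1+\eta)^N\prod_{i=1}^d\sum_{j=0}^N\binom Nj\mu_i^j=d!\,C\big((1+\eta)H(f)\big)^N.$$
If $\eta H(f)<\epsilon$, it follows that $(\Delta_{N+1}^d)<(H(f)+\epsilon)(\Delta_N^d)$ for some $N$. Take $Z=Z_N$.

Any fixed $W$ has a multiple inside some $Z_{N+1}^c$, so $\dim(V_m\cdot\sigma V_m\cdot W)\leq\dim Z_{N+1}^{m+c}$, which gives the stated inequality for large $m$. Finally, $F$ has transcendence degree $d-1$ over $k(t)$, so $\rk_tV_m=O(m^{d-1})$.
\end{proof}

\section{Concluding remarks}

\noindent
{\bf Removing the projections.}
For $d\geq2$, Theorem~\ref{thm:main} gives no information when $\rk_{t_i}V$ is comparable to $\dim V$. The example after Corollary~\ref{cor:poly} shows that this is unavoidable for some $f$, but there $f$ preserves a fibration. We expect that to be the only obstruction.

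\begin{conj}
Suppose that there is no field $k\subset F'\subset F$ with $\sigma F'\subseteq F'$ whose transcendence degree lies strictly between $0$ and $d$. Then, for every subspace $V$ of $F$,
$$\dim(V\cdot\sigma V)\geq H(f)\dim V-o(\dim V).$$
\end{conj}

Corollary~\ref{cor:curve} is the case $d=1$, but we have not been able to prove the conjecture in higher dimensions. For sets, Freiman's theorem supplies a direction with a small projection. For a general subspace, we do not know how to find a replacement for that direction.

\bigskip
\noindent
{\bf Correspondences.}
Our results generalise the bounds for $A+\cL A$. The sums $\cL_1A+\cL_2A$ of~\cite{CL22,CL25} correspond to monomial correspondences, whose optimal constant has an additional factor coming from the finite primes. The valuation in Lemma~\ref{lem:val} does not detect this factor. It would be interesting to find the optimal constant for an arbitrary algebraic correspondence, even on a curve.

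\bigskip
\noindent
{\bf Lower-order terms.}
We have made no attempt to optimise the dependence of $D$ on $\epsilon$. In view of the result of Balog and Shakan~\cite{BS14}, it is natural to ask whether the error term in Corollary~\ref{cor:curve} can be replaced by a constant depending only on $f$.

\end{document}
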